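\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corol}[lemma]{Corollary}
\newtheorem{otherthm}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diver}{div}

\begin{document}

\title[Persistent Adding Machines]
{Persistent Adding Machines and the Limits of Generic Ergodicity for Volume-Preserving Diffeomorphisms}
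\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an obstruction to ergodicity that survives conservative perturbations in any topology $C^r$ with $r>1$, however large the dimension.
On every compact manifold of dimension at least $3$ there is a volume-preserving diffeomorphism $f$, of class $C^s$ for all $s<r$, such that $h\circ f$ is non-ergodic for every volume-preserving $h$ that is $C^r$-close to the identity.
In fact most of the volume remains filled by orbit closures of Hausdorff dimension zero, with zero Lyapunov exponents.
By a recent theorem of Tang and Li, no such example exists for $r=1$.
The proof is a renormalization argument without small divisors, in which the dynamics cancels an unknown perturbation at every scale.
\end{abstract}


\maketitle

\section{Introduction}

Whether a conservative system can be made ergodic by a small perturbation depends on the meaning of ``small''.
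Oxtoby and Ulam \cite{OU} proved that this is always possible in the uniform topology.
In high regularity it is not: by the KAM theorems of Cheng--Sun, Herman and Xia \cite{CS,Yo,Xia}, families of invariant tori of codimension one that fill a set of positive volume can persist under all small volume-preserving perturbations.

The $C^1$ topology is now understood.
Building on \cite{BV}, Avila and Bochi \cite{AB} showed that the nonuniformly hyperbolic set of a $C^1$-generic conservative diffeomorphism is either null or a single ergodic component.
They conjectured that generically either all Lyapunov exponents vanish almost everywhere, or the map is ergodic and nonuniformly Anosov.
They also asked whether the maps with zero exponents are ergodic.
Avila, Crovisier and Wilkinson \cite{ACW} proved the conjecture, and Tang and Li \cite{TL} have just answered the question: ergodicity is $C^1$-generic.

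A wide gap separates this result from KAM theory.
The number of derivatives required by the KAM theorems grows with the dimension, and for Lagrangian tori such growth is known to be necessary (see \cite{CW}).
As far as we know, for fixed $r$ and large dimension there was no example of a diffeomorphism, of any smoothness, whose non-ergodicity survives all $C^r$-small perturbations.
One could therefore hope that ergodicity can always be created by $C^{1+\alpha}$-small perturbations, and even by $C^r$-small ones if the dimension is large.

\medskip

In this paper we show that \emph{non-ergodicity can persist as soon as the perturbation is small in $C^r$ for some $r>1$, in every dimension at least~$3$}.
The persistent objects are adding machines rather than tori.

\subsection{Persistent Non-Ergodicity}

Let $M$ be a closed connected manifold of dimension $d\ge3$, with a smooth volume $m$ of total mass one.
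For real $r\ge1$, let $\Diff^r_m(M)$ be the set of $m$-preserving $C^r$ diffeomorphisms with the $C^r$ topology.
For non-integer $r$ this is the usual H\"older topology.
The \emph{$q$-adic adding machine} is the translation by $1$ on $\varprojlim \Z/q^N\Z$.

\begin{thm}\label{t.main}
Let $r>1$ and $\eta\in(0,1)$.
There are a diffeomorphism $f\in\bigcap_{1\le s<r}\Diff^s_m(M)$ and a neighborhood $\cU$ of the identity in $\Diff^r_m(M)$ with the following property.
For every $h\in\cU$, the map $g=h\circ f$ has a compact invariant set $K$ such that:
\begin{enumerate}
\item $m(K)>1-\eta$;
\item $g|K$ is equicontinuous, and each orbit closure in $K$ is a factor of an adding machine and has Hausdorff dimension zero;
\item all Lyapunov exponents of $g$ vanish at almost every point of $K$.
\end{enumerate}
In particular, $m$ has uncountably many ergodic components for $g$.
\end{thm}

The map $f$ is not claimed to be of class $C^r$.
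So Theorem~\ref{t.main} falls short, by an arbitrarily small amount of regularity, of producing an open subset of $\Diff^r_m(M)$.
It does not decide whether ergodicity is generic in that space; see \S\ref{ss.questions}.
It does decide in which topologies \emph{every} diffeomorphism can be made ergodic.
Together with the density of ergodic maps in $\Diff^1_m(M)$ \cite[Theorem~1]{TL}, it gives:

\begin{corol}
Let $r\ge1$. The assertion
\begin{quote}
for every $f\in\Diff^1_m(M)$ there are $h\in \Diff^r_m(M)$ arbitrarily $C^r$-close to the identity such that $h\circ f$ is ergodic
\end{quote}
holds if and only if $r=1$.
For $r>1$ it remains false when restricted to maps $f$ of class $C^s$, for any $s\in[1,r)$.
\end{corol}

For instance, in every dimension $d\ge 3$ and for every $\alpha>0$, there is a conservative $C^2$ diffeomorphism that no $C^{2+\alpha}$-small perturbation makes ergodic.

These examples appear wherever domination is absent:

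\begin{corol}\label{c.dichotomy}
Let $r>1$. Each element of $\Diff^1_m(M)$ has a global dominated splitting or is a $C^1$-limit of maps $f$ as in Theorem~\ref{t.main}, with \textup{(1)} replaced by $m(K)>0$.
\end{corol}

\subsection{Cancellation and Renormalization}

Two results lead to Theorem~\ref{t.main}.
The first is algebraic (Theorem~\ref{t.words}).
Suppose that we may compose linear shears, but each of them is followed by a small unknown polynomial error, the same at every use.
Then any element of $\SL(d,\Q)$ is realized by a composition in which the errors cancel to first order, up to a conjugacy of a special form.

The second is a renormalization theorem (Theorem~\ref{t.renorm}).
For a certain sequence of maps $f_j$ of $\R^d$, every small perturbation of $f_j$ induces, on most small cubes of a cross-section, a perturbation of $f_{j+1}$ of controlled size.

The idea of averaging out an unknown perturbation by changing frames comes from quantum control, where it is called dynamical decoupling \cite{VKL}.
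Doing so while performing a prescribed operation is the idea of the dynamically corrected gates of Khodjasteh and Viola \cite{KV}.
Nested periodic towers go back to Anosov and Katok \cite{AK}, and prescribing renormalized iterates through compositions of elementary maps is a technique of Turaev \cite{Tu}.
A hierarchy in which each level protects the next one from noise is the principle behind G\'acs' reliable automata \cite{Ga}.

\subsection{Main Ideas of the Proof of Theorem~\ref{t.main}}

Each $f_j$ is a composition of $n+1$ shears along coordinate axes, where $n$ depends only on $d$.
If we ignore a small high-frequency term, called the \emph{signal}, then $f_j$ is piecewise affine outside thin walls, and most points have the same period $q$.

The signal is part of the first shear, and it acts at $n+1$ of the $q$ steps of the cycle.
At each of these steps it performs a miniature copy of one of the shears of $f_{j+1}$.
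So the return map $f_j^q$ is a rescaled copy of $f_{j+1}$.
The rescaling contracts the first axis by about $\lambda^r$ and the others by $\lambda$.
The signal always pushes along the first axis, and this makes the sum of the signals of all levels a function of class $C^s$ for every $s<r$.

Now insert errors between the shears.
The cycle is chosen so that the derivatives of order $p$ of the errors cancel, for each $p<r$, up to terms bounded by derivatives of higher order.
At order $r$ there is no cancellation, but the rescaling gains a large constant.
Thus the errors are subject to a triangular recursion, and they decay exponentially with $j$.
We can then let the walls become thinner at a polynomial rate, so that they occupy a summable proportion of the volume.

One difficulty needs care.
The signal is written at fixed positions, and an error that merely conjugates the cycle would already destroy the alignment with the signal.
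Theorem~\ref{t.words} ensures that the only conjugacy left is a shear along the first axis, which commutes with the signal.

\subsection{Questions}\label{ss.questions}

The main problem left open is to remove the loss of regularity.

\begin{question}
Is there a number $r$, independent of the dimension, such that $\Diff^r_m(M)$ always contains a nonempty open set of non-ergodic maps?
\end{question}

Our example stores the instructions for each scale in the map itself.
They must dominate any $C^r$-small perturbation at that scale, which is why $f$ is not $C^r$.
A smooth example would have to generate these instructions by iteration.

We also do not know whether Theorem~\ref{t.main} holds for surfaces or for symplectomorphisms.
In those settings the analogue of Lemma~\ref{l.fields}(a) is false.

\subsection{Organization of the Paper}

Section~\ref{s.prelim} contains elementary facts about compositions, shears and polynomial vector fields.
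In Section~\ref{s.words} we prove Theorem~\ref{t.words}.
The maps $f_j$ are constructed in Section~\ref{s.maps} and renormalized in Section~\ref{s.renorm}.
Theorem~\ref{t.main} and Corollary~\ref{c.dichotomy} are proved in Section~\ref{s.proof}.

\section{Preliminaries}\label{s.prelim}

Fix $d\ge3$ and $r>1$, and write $r=k+\alpha$ with $k\ge1$ an integer and $0<\alpha\le1$.
Unless stated otherwise, constants denoted by $C$, with or without a subscript, depend only on $d$ and $r$.

\subsection{Compositions of Small Maps}

Let $X$ be a vector field on a convex subset of $\R^d$.
We put $[X]_p=\sup\|D^pX\|$ for $0\le p\le k$, and we let $[X]_{k+1}$ be the $\alpha$-H\"older constant of $D^kX$.
Let $\|X\|=\sum_{p=0}^{k+1}[X]_p$.
Whether or not $r$ is an integer, this is bounded by a multiple of the $C^r$ norm.

\begin{lemma}\label{l.compose}
Let $F_1,\dots,F_N$ be vector fields on a ball of radius $\rho\le1$, with $\|F_\nu\|\le e\le\rho/(2N)$ and $[F_\nu]_{k+1}\le e'$.
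On the concentric ball of radius $\rho/2$, write $(\id+F_N)\circ\dots\circ(\id+F_1)=\id+F$. Then
$$
\Big[F-\sum_\nu F_\nu\Big]_p\le Ce^{1+\alpha}\quad(0\le p\le k),
\qquad
[F]_{k+1}\le C(e'+e^2),
$$
where $C$ may also depend on $N$.
\end{lemma}

\begin{proof}
We use induction on $N$.
Composing $\id+F$ with one more map $\id+F_\nu$ adds $F_\nu\circ(\id+F)$ to $F$.
By the chain rule, the $p$-th derivative of the added term is $(D^pF_\nu)\circ(\id+F)$ plus a sum of products.
Each product has at least two factors of the form $(D^{p'}F_\nu)\circ(\id+F)$ or $D^{p'}F$, with $1\le p'\le p$.
So the products have $C^\alpha$ norm $O(e^2)$.
The term $(D^pF_\nu)\circ(\id+F)$ differs from $D^pF_\nu$ by $O(e^{1+\alpha})$, and for $p=k$ its H\"older constant is $O(e')$.
\end{proof}

\subsection{Shears}

Let $\mathbf e_1,\dots,\mathbf e_d$ be the standard basis.
A \emph{shear along the axis $a$} is a map $x\mapsto x+\psi(x)\mathbf e_a$ of $\R^d$, where the \emph{profile} $\psi$ does not depend on $x_a$.
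Shears preserve volume.
Two shears along the same axis commute, and their profiles add.
The linear shear with profile $tx_b$, where $b\neq a$, is denoted by $U_{ab}(t)$.

\begin{lemma}\label{l.cutoff}
Let $B$ be a cube and let $S$ be a $C^s$ shear, $s\ge1$, whose profile satisfies $|\psi|\le c$.
Then $S$ coincides on $B$ with the time-one map of a divergence-free $C^s$ vector field supported in the $(c+1)$-neighborhood of $B$.
For fixed $B$ and $c$, this field depends linearly on $\psi$.
\end{lemma}

\begin{proof}
Let $a$ be the axis of $S$, take $b\ne a$, and let $I=\int_0^{x_b}\psi\,dx_b$.
Let $\chi$ be a smooth cutoff with the required support, equal to $1$ on the $c$-neighborhood of $B$.
Take the field $\partial_b(\chi I)\mathbf e_a-\partial_a(\chi I)\mathbf e_b$.
It is $C^s$, because $\partial_bI=\psi$ and $\partial_aI=0$.
\end{proof}

\subsection{Polynomial Vector Fields}

If $L$ is an invertible affine map and $X$ is a vector field, let $L^*X=(DL)^{-1}\,X\circ L$.
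Thus $(L\circ L')^*=L'^*L^*$.
Let $V$ be the space of divergence-free polynomial vector fields on $\R^d$ of degree at most $k$.
It is graded by degree, and $\SL(d,\R)$ acts on it preserving the grading.

\begin{lemma}\label{l.fields}
Let $X\in V$.
\begin{enumerate}
\item[(a)] If $X$ is invariant under $\SO(d)$ then $X=0$.
\item[(b)] If $X$ is invariant under $U_{1b}(t)$ for all $b\ne1$ and $t\in\Q$, then $\id+X$ is a shear along the first axis.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $d\ge3$, the stabilizer of $x\ne0$ in $\SO(d)$ fixes only the multiples of $x$.
So $X$ is radial.
Its flux through every sphere is zero, and therefore $X=0$.

(b) The field $X$ commutes with $x_b\mathbf e_1$, that is, $x_b\,\partial_1X=X_b\mathbf e_1$.
So for $b\ne1$ we have $\partial_1X_b=0$ and $X_b=x_b\phi$, where $\phi=\partial_1X_1$.
In particular $\partial_1\phi=0$, and $0=\diver X=d\cdot\phi+\sum_bx_b\partial_b\phi$.
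Applying Euler's identity to each homogeneous part, we get $\phi=0$.
\end{proof}

We will use the following classical fact.

\begin{otherthm}[{\cite[\S16]{BMS}}; see also \cite{St}]\label{t.BMS}
For $d\ge3$, every group homomorphism $\SL(d,\Q)\to\mathrm{GL}(N,\Q)$ is polynomial.
In particular, it is a completely reducible representation.
\end{otherthm}

It follows that every affine action of $\SL(d,\Q)$ on a finite-dimensional rational vector space has a fixed point.
Indeed, one regards the space as an affine hyperplane in a linear representation, and takes an invariant line complementary to its direction.

\section{Self-Correcting Words}\label{s.words}

\subsection{Words and Their Errors}\label{ss.slots}

Let $n=(d-1)^2+6$.
We fix a list of $n+1$ \emph{slots}, numbered from $0$ to $n$.
Slot $i$ has an axis $a_i$ and a matrix $M_i$, which may depend on parameters:
\begin{itemize}
\item slot $0$ has axis $1$ and matrix $\prod_{b\ne1}U_{1b}(u_b)$;
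\item next, for each pair $(a,b)$ with $a\ne2$ and $b\ne a$, there is a slot with axis $a$ and matrix $U_{ab}(t_{ab})$;
\item next come three slots with axes $2,1,2$ and matrices $U_{21}(1)$, $U_{13}(t_*)$, $U_{21}(-1)$;
\item the last three slots have axes $3,2,3$ and identity matrices.
\end{itemize}
The second coordinate will serve as a clock, which is why no slot with axis $2$ carries a parameter.

A \emph{letter} is an assignment of rational values to the parameters $u_b$, $t_{ab}$, $t_*$, at most one of which is non-zero.
Its \emph{inverse} is obtained by changing the sign.
The letter with all parameters zero is denoted by $o$.
A \emph{word} is a finite sequence of letters, read from left to right.
Its inverse consists of the inverse letters in the opposite order.
A word is \emph{trivial} if it can be reduced to the empty word by deleting adjacent pairs of inverse letters.

Let $\cH$ be the rational vector space of degree-preserving linear maps $V^{n+1}\to V$ that are defined over $\Q$.
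A matrix $A\in\SL(d,\Q)$ acts on $\cH$ by $v\mapsto A^*v=A^*\circ v$.
By Lemma~\ref{l.fields}(a), no non-zero element of $\cH\otimes\R$ is fixed by $\SO(d)$, and hence none is fixed by $\SL(d,\Q)$.

Each word $\omega$ has a \emph{linear part} $A(\omega)\in\SL(d,\Q)$ and an \emph{error} $E(\omega)\in\cH$.
For a single letter they are
$$
A=M_n\cdots M_0,
\qquad
E(Y_0,\dots,Y_n)=\sum_{i=0}^n(M_i\cdots M_0)^*Y_i .
$$
They extend to all words by the rules
\begin{equation}\label{e.cocycle}
A(\omega\omega')=A(\omega')A(\omega),
\qquad
E(\omega\omega')=E(\omega)+A(\omega)^*E(\omega').
\end{equation}
So if $\id+Y_i$ is inserted after every occurrence of slot $i$, then to first order the word produces the map $A(\omega)\circ\big(\id+E(\omega)(Y_0,\dots,Y_n)\big)$.
A trivial word has linear part $I$, but its error need not vanish.

Every element of $\SL(d,\Q)$ is the linear part of a word.
Indeed, single letters give $U_{ab}(t)$ for $a\ne2$, and also
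$$
U_{21}(-1)U_{13}(t)U_{21}(1)=U_{13}(t)U_{23}(-t).
$$
So we obtain $U_{23}(t)$, and its commutators with $U_{3b}(1)$ give the remaining elementary matrices.

\subsection{Cancellation of the Errors}

Fix signed permutation matrices $O_0,\dots,O_{n+1}\in\SL(d,\Z)$ such that $O_0=O_{n+1}=I$ and $O_i\mathbf e_{a_i}=\mathbf e_1$ for $0\le i\le n$.

\begin{thm}\label{t.words}
There are nonempty words $\omega_0,\dots,\omega_n$ and an element $\Phi\in\cH$ such that:
\begin{enumerate}
\item $A(\omega_i)=O_{i+1}O_i^{-1}$ and $E(\omega_i)=A(\omega_i)^*\Phi-\Phi$ for each $i$;
\item the word $\omega_0\omega_1\cdots\omega_n$ is trivial;
\item for every $Y\in V^{n+1}$, the map $\id+\Phi(Y)$ is a shear along the first axis.
\end{enumerate}
\end{thm}

The inverse of a word does not undo its error, since it has errors of its own.
The first step is to find a word that does.

\begin{lemma}\label{l.inverse}
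For every word $\omega$ there is a word $\omega^\sharp$ such that $\omega\omega^\sharp$ is trivial and $E(\omega\omega^\sharp)=0$.
\end{lemma}

\begin{proof}
Let $\cN_0\subset\cH$ be the set of errors of trivial words.
It contains $0$ and is closed under addition.
It suffices to show that $\cN_0$ is a group.
We can then take $\omega^\sharp=\omega^{-1}\tau$, where $\tau$ is a trivial word with $E(\tau)=-E(\omega\omega^{-1})$.

Let $\xi$ be a real linear functional that is nonnegative on $\cN_0$.
Let $v=E(\tau)$ with $\tau$ trivial.
For any word $\omega$ and any $N\ge1$, the word $\omega\tau^N\omega^{-1}$ is trivial, and its error is $E(\omega\omega^{-1})+NA(\omega)^*v$.
Letting $N\to\infty$, we find that $\xi(A^*v)\ge0$ for every $A\in\SL(d,\Q)$.
By density, the same holds for every $A\in\SO(d)$.
The Haar average of $A^*v$ over $\SO(d)$ is invariant, and hence zero.
Therefore $\xi(v)=0$.

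So no closed half-space of the real span of $\cN_0$ contains $\cN_0$.
This means that the convex cone generated by $\cN_0$ is the whole span.
In particular, if $v\in\cN_0$ then $-v$ is a combination of elements of $\cN_0$ with nonnegative coefficients.
The coefficients can be taken rational, because a nonempty rational polyhedron has a rational point.
Thus $-Nv\in\cN_0$ for some integer $N\ge1$, and $-v=(N-1)v+(-Nv)\in\cN_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.words}]
By Lemma~\ref{l.inverse}, the pairs $(A(\omega),E(\omega))$ form a group $\cG$ under the law $(A,v)(A',v')=(A'A,\,v+A^*v')$.
Let
$$
\cN=\{v\in\cH;\ (I,v)\in\cG\}.
$$
This is an additive group.
It is invariant under $\SL(d,\Q)$, because conjugating $(I,v)$ by $(A,v')$ gives $(I,A^*v)$.

We claim that $\cN$ is a rational subspace.
Let $\cN'$ be the largest rational subspace contained in $\cN$; it is invariant.
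By complete reducibility, $\cH/\cN'$ has no non-zero fixed vector.
Suppose that $v\in\cN/\cN'$ is non-zero.
Then for some $a$, $b$ the polynomial $t\mapsto U_{ab}(t)^*v$ has degree $N\ge1$.
Its values at rational $t$ lie in the group $\cN/\cN'$.
Its $N$-th finite difference with increments $t,1,\dots,1$ is $N!\,t$ times the leading coefficient.
So $\cN/\cN'$ contains a rational line, contrary to the maximality of $\cN'$.
This proves the claim.

For $A\in\SL(d,\Q)$, let $c(A)\in\cH/\cN$ be the class formed by the $v$ such that $(A,v)\in\cG$.
Then $c(A'A)=c(A)+A^*c(A')$, so the maps $z\mapsto A^*z-c(A)$ define an affine right action on $\cH/\cN$.
By Theorem~\ref{t.BMS}, this action has a fixed point $z$.
Let $\Phi$ be the lift of $z$ to an invariant complement of $\cN$.
We obtain
\begin{equation}\label{e.section}
(A,\,A^*\Phi-\Phi)\in\cG\quad\text{for every }A\in\SL(d,\Q).
\end{equation}

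The letter with $u_b=t$ has linear part $U=U_{1b}(t)$.
Its error is $U^*E(o)$, because slot $0$ precedes all the inserted errors.
Since $E(o)\in\cN$, we get $c(U)=0$.
Hence $U^*z=z$, and so $U^*\Phi=\Phi$.
Now (3) follows from Lemma~\ref{l.fields}(b).

By \eqref{e.section}, there are words $\omega_i$ that satisfy (1).
Appending $oo^\sharp$ makes them nonempty.
By \eqref{e.cocycle}, their concatenation $\omega$ has linear part $I$ and error $0$.
The same is then true of $\omega^\sharp$.
Replacing $\omega_n$ by $\omega_n\omega^\sharp$ preserves (1) and gives (2).
\end{proof}

We fix these words from now on.
Let $q\ge n+1$ be the length of $\omega_0\cdots\omega_n$.
We number its letters from $0$ to $q-1$, and let $\ell_i$ be the number of the first letter of $\omega_i$.
The values of $u_b$, $t_{ab}$, $t_*$ along this word are regarded as $q$-periodic sequences.

\section{A Hierarchy of Maps}\label{s.maps}

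\subsection{The Skeleton}

Let $R$ be a large integer.
We mollify functions of one variable with the kernel $R\beta(Rt)$, where $\beta$ is a fixed smooth even probability density supported in $[-1,1]$.
For a $q$-periodic sequence $c=(c_\ell)$, let $\langle c\rangle$ be the mollification of $t\mapsto c_{\lfloor t\rfloor}$.
Let $\theta$ be the mollification of $t-\lfloor t\rfloor$, and let $\sigma(t)=\theta(Rt)/R$.
Then $|\sigma|\le1/R$, and
\begin{equation}\label{e.flat}
\begin{aligned}
\langle c\rangle(t)&=c_{\lfloor t\rfloor} &&\text{if }\dist(t,\Z)\ge R^{-1},\\
\sigma(t)&=t-\lfloor Rt\rfloor/R &&\text{if }\dist(t,R^{-1}\Z)\ge R^{-2}.
\end{aligned}
\end{equation}

We attach to the slots of \S\ref{ss.slots} smooth shears $S_0^\circ,S_1,\dots,S_n$ along the corresponding axes.
Following the four items of that list, their profiles are:
\begin{gather*}
\textstyle\sum_{b\ne1}\langle u_b\rangle(x_2)\,\sigma(x_b);\\
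\langle t_{ab}\rangle(x_2)\,\sigma(x_b);\\
\sigma(x_1),\qquad\langle t_*\rangle(x_2)\,\sigma(x_3),\qquad-\sigma(x_1);\\
\langle c\rangle(x_2),\qquad\langle c'\rangle(x_3),\qquad-\langle c\rangle(x_2-1).
\end{gather*}
In the last line, $c_\ell\in\{0,\dots,q-1\}$ is the residue of $\ell$ modulo $q$, while $c'_\ell=1-q$ if $q$ divides $\ell$ and $c'_\ell=1$ otherwise.
The last three shears form the \emph{clock}.
All the shears commute with the translations in $q\Z^d$.
Those of the clock move points by at most $q$, and the others by at most $C/R$.

The \emph{skeleton} is the map $T=S_n\circ\dots\circ S_1\circ S_0^\circ$.
The \emph{phase} of a point $x$ is $\lfloor x_2\rfloor \bmod q$.
Whenever a map is given as a composition of factors, a \emph{partial iterate} of length at most $N$ is the composition of an initial segment of the factors of its $N$-th power.

A point $x$ of phase $0$ is \emph{good} if all its images $y$ under partial iterates of $T$ of length at most $q$, including $y=x$, satisfy
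\begin{equation}\label{e.good}
\dist(y_a,\Z)\ge C_1R^{-1},
\quad
\dist(y_a,R^{-1}\Z)\ge C_1R^{-2}
\qquad(1\le a\le d).
\end{equation}
The constant $C_1$ is chosen in the next proof.

\begin{lemma}\label{l.skeleton}
The good points form a $q\Z^d$-periodic set of density at least $(1-C/R)/q$.
On the ball of radius $3dR^{-2}$ around a good point:
\begin{enumerate}
\item each partial iterate of $T$ of length at most $q$ is affine, and its linear part is the corresponding product of the slot matrices along the word $\omega_0\cdots\omega_n$;
\item its translation part lies in $(\kappa R)^{-1}\Z^d$, for an integer $\kappa$ that depends only on $d$ and $r$;
\item the coordinates of all points of its image satisfy both conditions in \eqref{e.flat};
\item the image under $T^\ell$ has phase $\ell$ for $0\le \ell<q$, and $T^q=\id$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set where \eqref{e.good} fails is periodic and has density $O(C_1/R)$.
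The partial iterates preserve volume and commute with $q\Z^d$, so the density estimate follows.

Take $C_1$ so large that, along a good orbit, the shears outside the clock do not change the integer part of any coordinate.
Along such an orbit, the first shear of the clock adds the phase $\ell$ to $x_3$.
The second adds $1$ or $1-q$ to $x_2$, so the phase becomes $\ell+1$.
The third restores $x_3$.
The value $1-q$ occurs exactly when $\ell+\lfloor x_3\rfloor\equiv0 \pmod q$, that is, once in $q$ steps.
So the $q$ integer translations made by the clock have sum zero.

At phase $\ell$, the brackets in the other shears equal the parameters of the $\ell$-th letter.
There are only finitely many products of slot matrices to consider, and they do not depend on $R$.
So, by induction on the number of factors, each image of the ball lies within $CR^{-2}$ of a point that satisfies \eqref{e.good}.
If $C_1$ is large, then \eqref{e.flat} applies on this image, and the next factor is affine there.
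This proves (1) and (3).
Each factor has a fixed rational linear part, and its translation part lies in a fixed rational multiple of $R^{-1}\Z^d$.
This gives (2).

Finally, omit the clock from $T$ and replace the brackets by the parameters of a letter.
We obtain a diffeomorphism of $\R^d$ that commutes with $\Z^d$, and inverse letters give inverse diffeomorphisms.
On our ball, $T^q$ is the composition of these diffeomorphisms along a trivial word, interlaced with the translations of the clock.
Hence $T^q=\id$ there.
\end{proof}

\subsection{The Signal}

Let $\Gamma\ge1$ be a constant, to be fixed in \S\ref{ss.iterate}.
Let $j_0$ be an integer that is large in terms of $d$, $r$ and $\Gamma$.
For $j\ge0$, put
$$
R_j=(j+j_0)^2,\qquad\lambda_j=(\kappa qR_j^4)^{-1}.
$$
Since $r>1$, we can choose $\mu_j$ such that
\begin{equation}\label{e.mu}
\Gamma\lambda_j^r\le\mu_j\le2\Gamma\lambda_j^r\le\lambda_j,
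\qquad
\mu_j^{-1}\in\kappa qR_j\Z .
\end{equation}
Let $D_j=\mathrm{diag}(\mu_j,\lambda_j,\dots,\lambda_j)$.
Let $S_{j,0}^\circ,S_{j,1},\dots,S_{j,n}$ be the factors of the skeleton $T_j$ with $R=R_j$.

We now define shears $S_{j,0}$ along the first axis, for all $j$ at once.
Put
$$
\hat S_{j,i}=D_j\circ S_{j+1,i}\circ D_j^{-1}\qquad(0\le i\le n).
$$
Then $O_i\hat S_{j,i}O_i^{-1}$ is a shear along the first axis; call its profile $\psi_{j,i}$.
Let $\chi_{j,i}$ be the bracket, at scale $R_j$, of the indicator sequence of $\ell_i+q\Z$.
We require the profile of $S_{j,0}$ to be
\begin{equation}\label{e.signal}
\Psi_j=\Psi_j^\circ+\sum_{i=0}^n\chi_{j,i}(x_2)\,\psi_{j,i},
\end{equation}
where $\Psi_j^\circ$ is the profile of $S_{j,0}^\circ$.
The sum in \eqref{e.signal} is the \emph{signal}.
The definition is recursive, because $\psi_{j,0}(x)=\mu_j\Psi_{j+1}(x/\lambda_j)$.

\begin{lemma}\label{l.regular}
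The equations \eqref{e.signal} have a solution in which each $\Psi_j$ is independent of $x_1$, is $q\Z^d$-periodic, is bounded by $1$, and is of class $C^s$ for every $s<r$.
\end{lemma}

\begin{proof}
Write \eqref{e.signal} as $\Psi_j(x)=\phi_j(x)+\mu_j\chi_{j,0}(x_2)\Psi_{j+1}(x/\lambda_j)$.
The function $\phi_j$ is smooth and periodic, and $|\phi_j|\le C/R_j\le1/2$.
The derivatives of $\phi_j$ and $\chi_{j,0}$ up to order $k+1$ are bounded by $R_j^C$.
Let $\delta_j=\lambda_0\cdots\lambda_{j-1}$, and define
$$
\Psi_0(x)=\sum_{j\ge0}\mu_0\cdots\mu_{j-1}\;\phi_j(x/\delta_j)\prod_{i<j}\chi_{i,0}(x_2/\delta_i).
$$
The other $\Psi_j$ are defined in the same way, with shifted indices.
These series converge uniformly and solve the equations.
They are bounded by $1$, and they are periodic because the numbers $\lambda_i^{-1}$ are integers.

Apart from the constant $\mu_0\cdots\mu_{j-1}$, the $j$-th term is a product of $j+1\le R_j$ functions bounded by $1$.
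By the Leibniz rule, the $C^{k+1}$ norm of this product is at most $R_j^C\delta_j^{-k-1}$.
By interpolation and \eqref{e.mu}, the $C^s$ norm of the $j$-th term is at most a constant times
$$
R_j^C\,\mu_0\cdots\mu_{j-1}\,\delta_j^{-s}\le R_j^C\prod_{i<j}2\Gamma\lambda_i^{r-s}.
$$
This is summable if $s<r$, since $\lambda_i\to0$.
\end{proof}

The maps of the hierarchy are $f_j=S_{j,n}\circ\dots\circ S_{j,1}\circ S_{j,0}$.

\section{Renormalization}\label{s.renorm}

\subsection{One Step}

A \emph{system of level $j$} consists of a box $B\subset\R^d$, with sides parallel to the axes and of length at least $R_j$, and of injective maps $h_i=\id+X_i\colon B\to\R^d$, $0\le i\le n$, with Jacobian $1$ and $\|X_i\|<\infty$.
It defines the map
$$
g=h_n\circ S_{j,n}\circ\dots\circ h_1\circ S_{j,1}\circ h_0\circ S_{j,0}.
$$
The domain $\dom g$ is the set of points of $B$ whose successive images under these factors all lie in $B$.
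The map $g$ is injective and preserves volume, and we also use the letter $g$ for the system.
The size of the perturbation is measured by
$$
e_p=\max_i\,[X_i]_p\quad(0\le p\le k+1),
\qquad
e=e_0+\dots+e_{k+1}.
$$

\begin{thm}\label{t.renorm}
There is a constant $C_*\ge 1$, depending only on $d$ and $r$, such that the following holds if $j_0$ is large.
Let $g$ be a system of level $j$ on a box $B$, with $e\le R_j^{-4}$.
Then there are finitely many cubes $Q\subset B$ and, for each of them, a shear $\pi_Q$ and a system $g_Q$ of level $j+1$ on $D_j^{-1}Q$, with the following properties.
We write $\Theta_Q=\pi_Q\circ D_j$.
\begin{enumerate}
\item The cubes have total volume at least $(1-C_*/R_j)\vol(B)/q$.
\item On $\dom g_Q$, the map $g^q\circ\Theta_Q$ is defined and equals $\Theta_Q\circ g_Q$.
\item The sets $g^\ell\Theta_Q(\dom g_Q)$, for all $Q$ and $0\le\ell<q$, are pairwise disjoint.
\item If $G$ is a partial iterate of $g$ of length at most $q$, then $G\circ\Theta_Q=H\circ G'$ on $\dom g_Q$, where $G'$ is a partial iterate of $g_Q$ of length at most $1$.
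The map $H$ is defined on $D_j^{-1}Q$, is $C_*\lambda_j$-Lipschitz, and has image of diameter at most $C_*$.
\item The sizes $e'_p$ of the system $g_Q$ satisfy
\begin{align*}
e'_p&\le C_*\mu_j^{-1}\big(e_{p+1}+\dots+e_{k+1}+e^{1+\alpha}\big)\qquad(0\le p\le k),\\
e'_{k+1}&\le C_*\lambda_j^r\mu_j^{-1}\big(e_{k+1}+e^{1+\alpha}\big).
\end{align*}
\end{enumerate}
\end{thm}

Note that $C_*$ does not depend on $\Gamma$.

\begin{proof}
We omit the index $j$.

\smallskip
\emph{The cubes:}
Consider the cubes of the grid $R^{-2}\Z^d$ that contain a good point and lie in $B$ at distance at least $C_2$ from $\partial B$.
Here $C_2-1$ is a bound for the displacement of all partial iterates of $T$ of length at most $q$.
Shrink each cube by the factor $1-1/R$ about its center.
The resulting cubes $Q$ are at distance at least $R^{-3}$ from each other.
Since the sides of $B$ have length at least $R$, Lemma~\ref{l.skeleton} gives (1).
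The sides of $D^{-1}Q$ have length at least $R^{-2}/(2\lambda)\ge R_{j+1}$.

Fix one cube $Q$, with center $x_0$.
Let $\Omega$ be the ball of radius $2dR^{-2}$ around $x_0$.
Lemma~\ref{l.skeleton} applies on $\Omega$, and $Q$ lies in the concentric ball of half the radius.
Put $\ell_{n+1}=q$, and let $L_i$ be the affine map that coincides with $T^{\ell_i}$ on $\Omega$.
Its linear part is $O_i$, and $L_0=L_{n+1}=\id$.

The shear $\hat S_i$ commutes with the lattice $qD\Z^d$, which contains $(\kappa R)^{-1}\Z^d$.
By Lemma~\ref{l.skeleton}(2), it follows that
\begin{equation}\label{e.align}
(O_i\hat S_iO_i^{-1})\circ L_i=L_i\circ\hat S_i\qquad(0\le i\le n).
\end{equation}

\smallskip
\emph{The charts:}
Since $\det(I+DX_i)=1$, the divergence of $X_i$ is a polynomial in $DX_i$ without constant or linear terms.
So its derivatives up to order $k-1$ are $O(e^2)$.
Fix a degree-preserving projection from polynomial fields of degree at most $k$ onto $V$.
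Let $Y_i\in V$ be the projection of the Taylor polynomial of $X_i(x_0+\cdot)$.
Writing $Y^{(p)}$ for the part of degree $p$ of a polynomial field $Y$, we have
\begin{equation}\label{e.taylor}
\|D^pY_i^{(p)}\|\le Ce_p,
\qquad
\|D^pX_i(x_0)-D^pY_i^{(p)}\|\le Ce^2
\qquad(0\le p\le k).
\end{equation}
Put $Y=(Y_0,\dots,Y_n)$ and $Z=\Phi(Y)$. Define
$$
Z_i(x)=(O_i^*Z)(x-x_0),
\qquad
\Lambda_i=L_i\circ(\id+Z_i)
\qquad(0\le i\le n+1).
$$
By Theorem~\ref{t.words}(3), each $\id+Z_i$ is a shear, with inverse $\id-Z_i$.
For $i\le n$ its axis is $a_i$, so it commutes with $\hat S_i$.
Thus \eqref{e.align} gives
\begin{equation}\label{e.align2}
(O_i\hat S_iO_i^{-1})\circ\Lambda_i=\Lambda_i\circ\hat S_i .
\end{equation}
Let $\pi_Q=\Lambda_0=\Lambda_{n+1}$.

\smallskip
\emph{The new system:}
Let $g^\circ$ be obtained from $g$ by replacing $S_0$ with $S_0^\circ$, that is, by omitting the signal.
On $Q$, define
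$$
\tilde h_i=\Lambda_{i+1}^{-1}\circ(g^\circ)^{\ell_{i+1}-\ell_i}\circ\Lambda_i\qquad(0\le i\le n).
$$
For affine $L$ we have $(\id+X)\circ L=L\circ(\id+L^*X)$.
Applying this repeatedly, we obtain
\begin{equation}\label{e.product}
\tilde h_i=(\id-Z_{i+1})\circ(\id+F_N)\circ\dots\circ(\id+F_1)\circ(\id+Z_i).
\end{equation}
There is one field $F_\nu$ for each slot of each letter of $\omega_i$.
It equals $P_\nu^*X_{i(\nu)}$, where $i(\nu)$ is the number of the slot and $P_\nu$ is the affine partial iterate of $T$ that starts on $\Omega$ and ends with that slot.
All the fields in \eqref{e.product} have norm at most $Ce\le CR^{-4}$ on $\Omega$.
So the successive images of $Q$ in \eqref{e.product} stay in $\Omega$.
This justifies the use of the affine formulas, and shows that $\tilde h_i$ is well defined.
It is injective and has Jacobian $1$.
Let $g_Q$ be the system of level $j+1$ on $D^{-1}Q$ given by the maps $D^{-1}\tilde h_iD$.

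We now restore the signal.
By Lemma~\ref{l.skeleton}(3), (4) and \eqref{e.signal}, at the points under consideration $S_0$ equals $S_0^\circ\circ O_i\hat S_iO_i^{-1}$ if the phase is $\ell_i$, and it equals $S_0^\circ$ at all other phases.
Hence, by \eqref{e.align2},
\begin{equation}\label{e.passage}
g^{\ell_{i+1}-\ell_i}(\Lambda_ix)=\Lambda_{i+1}\big(\tilde h_i\hat S_ix\big)
\quad\text{whenever }x\in Q\text{ and }\hat S_ix\in Q.
\end{equation}
Composing these identities gives (2).

Stopping in the middle of \eqref{e.passage} gives (4).
In this case $H$ is the composition of $D$, some $\Lambda_i$, and a partial iterate of $g^\circ$.
The composition of the last two is $C$-Lipschitz on $Q$.

The sets in (3) with different values of $\ell$ have different phases.
Those with the same $\ell$ are disjoint, because $g$ is injective and $\pi_Q$ moves the points of $Q$ by at most $Ce<R^{-3}/2$.

\smallskip
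\emph{The estimates:}
Let $F=Z_i+\sum_\nu F_\nu-Z_{i+1}$, and fix $p\le k$.
For $x\in Q$, all the points $P_\nu x$ lie in the convex set $B$ at distance at most $C$ from $x_0$.
So $D^pX_{i(\nu)}(P_\nu x)$ differs from $D^pX_{i(\nu)}(x_0)$ by at most $Ce_{p+1}$.
Since $\Phi$ preserves degrees, the part of degree $p'$ of $Z$ has coefficients $O(e_{p'})$.
Combining these facts with \eqref{e.taylor}, we find that $D^pF(x)$ differs by at most $C(e_{p+1}+\dots+e_{k+1}+e^2)$ from the $p$-th derivative of the part of degree $p$ of
$$
O_i^*Z+\sum_\nu(DP_\nu)^*Y_{i(\nu)}-O_{i+1}^*Z
=O_i^*\big(Z+E(\omega_i)(Y)\big)-O_{i+1}^*Z .
$$
By Theorem~\ref{t.words}(1), this field equals $O_i^*A(\omega_i)^*Z-O_{i+1}^*Z=0$.
Lemma~\ref{l.compose}, applied to \eqref{e.product}, now gives the following bounds on $Q$:
\begin{align*}
[\tilde h_i-\id]_p&\le C\big(e_{p+1}+\dots+e_{k+1}+e^{1+\alpha}\big)\qquad(0\le p\le k),\\
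[\tilde h_i-\id]_{k+1}&\le C\big(e_{k+1}+e^2\big).
\end{align*}
In the second line we used that $[Z_i]_{k+1}=[Z_{i+1}]_{k+1}=0$.

Finally, $\|D\|=\lambda$ and $\|D^{-1}\|=\mu^{-1}$.
So conjugation by $D$ multiplies $[\,\cdot\,]_p$ by at most $\lambda^p\mu^{-1}\le\mu^{-1}$ for $p\le k$, and it multiplies $[\,\cdot\,]_{k+1}$ by at most $\lambda^r\mu^{-1}$.
This proves (5).
\end{proof}

\subsection{Infinitely Many Steps}\label{ss.iterate}

We now fix $\Gamma=6C_*$, and then a large $j_0$.
Let $N_j=\lambda_j^{-r}$.
This sequence is increasing, and it grows polynomially in $j$.
So we can choose $\eps_0>0$ so small that $\eps_j=2^{-j}\eps_0$ satisfies
\begin{equation}\label{e.small}
2\eps_jN_j^{k+1}\le R_j^{-4}
\quad\text{and}\quad
\big(2\eps_jN_j^{k+1}\big)^{1+\alpha}\le\eps_j
\qquad\text{for all }j\ge0.
\end{equation}
Call a system of level $j$ \emph{admissible} if
$$
e_p\le\eps_jN_j^{k+1-p}\qquad(0\le p\le k+1).
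$$

\begin{lemma}\label{l.admissible}
Theorem~\ref{t.renorm} applies to every admissible system $g$, and all the systems $g_Q$ are admissible.
\end{lemma}

\begin{proof}
We have $e\le2\eps_jN_j^{k+1}$.
So $e\le R_j^{-4}$ and $e^{1+\alpha}\le\eps_j$, by \eqref{e.small}.
By \eqref{e.mu}, we have $\mu_j^{-1}\le N_j/\Gamma$.
Hence, for $p\le k$,
$$
e'_p\le\frac{C_*}{\Gamma}N_j\big(2\eps_jN_j^{k-p}+\eps_j\big)\le\frac{\eps_j}{2}N_j^{k+1-p}\le\eps_{j+1}N_{j+1}^{k+1-p}.
$$
Likewise $e'_{k+1}\le2C_*\eps_j/\Gamma\le\eps_{j+1}$.
\end{proof}

\section{Proof of the Main Result}\label{s.proof}

We first prove a version of Theorem~\ref{t.main} in $\R^d$, and then transplant it to the manifold.
For $N\ge1$, let
$$
\Delta_N=C_*^N\lambda_0\cdots\lambda_{N-2}.
$$
This sequence tends to zero faster than any exponential.

\begin{lemma}\label{l.main}
Let $g$ be an admissible system of level $0$ on a box $B$.
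There is a set of volume at least $(1-C/j_0)\vol(B)$ whose points $x$ have their whole forward orbit in $\dom g$ and satisfy
\begin{equation}\label{e.almost}
\big|g^{\ell+tq^N}(x)-g^\ell(x)\big|\le\Delta_N
\qquad\text{for all integers }N\ge1\text{ and }\ell,t\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
For every admissible system $g$, of any level $j$, we define sets $K_N(g)$ by induction on $N$.
Let $K_0(g)$ be the set where $g^2$ is defined, and let
$$
K_{N+1}(g)=\bigcup_Q\bigcup_{0\le\ell<q}g^\ell\,\Theta_Q\big(K_N(g_Q)\big).
$$
This makes sense by Lemma~\ref{l.admissible}.
The factors of $g$ move points by at most $C$, so $K_0(g)$ fills a proportion at least $1-C/R_j$ of the box.
The map $g$ preserves volume, and $\Theta_Q$ has the same constant Jacobian as $D_j$.
By Theorem~\ref{t.renorm}(1), (3) and induction, $K_N(g)$ fills a proportion at least
$$
\prod_{i=j}^{j+N}(1-C/R_i)\ge1-C/j_0 .
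$$

Now let $g$ have level $0$.
Renormalizing $N\ge1$ times gives systems $g'$ of level $N$ and charts $\Theta$ such that $g^{q^N}\circ\Theta=\Theta\circ g'$ on $\dom g'$.
Let $G$ be a partial iterate of $g$ of length at most $q^N$.
By repeated use of Theorem~\ref{t.renorm}(2), (4), we can write
$$
G\circ\Theta=H_0\circ\dots\circ H_{N-1}\circ G'\quad\text{on }\dom g',
$$
where $G'$ is a partial iterate of $g'$, the map $H_i$ is $C_*\lambda_i$-Lipschitz, and the image of $H_{N-1}$ has diameter at most $C_*$.
So each of the sets $g^\ell\Theta(\dom g')$, $0\le\ell<q^N$, has diameter at most $\Delta_N$.

Let $x\in K_{N'}(g)$ with $N'>N$.
Then $x=g^{\ell'}\Theta(y)$ for one of these charts, where $\ell'<q^{N'}$ and $y$ can be iterated $2q^{N'-N}$ times by $g'$.
So the iterates of $x$ up to time $q^{N'}$ are defined, and they visit the sets $g^\ell\Theta(\dom g')$ cyclically.
Therefore \eqref{e.almost} holds whenever $\ell+tq^N\le q^{N'}$.
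The set $\limsup_{N'}K_{N'}(g)$ has all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $B$ be the cube of side $R_0$ centered at the origin.
Cut off each of the shears $S_{0,i}$ by Lemma~\ref{l.cutoff}, and compose them.
The result is a volume-preserving diffeomorphism supported in the interior of the concentric cube $B'$ of side $R_0+C$.
By Lemma~\ref{l.regular}, it is $C^s$ for all $s<r$.

Choose finitely many disjoint closed cubes in $M$, in charts where $m$ is Lebesgue measure, with total measure greater than $1-\eta/2$.
Identify each of them with $B'$ by a homothety.
Let $f$ be the diffeomorphism above on each cube, and the identity elsewhere.

Let $h\in\Diff^r_m(M)$ be close enough to the identity.
In each cube, the choice $h_n=h$ and $h_0=\dots=h_{n-1}=\id$ gives an admissible system of level $0$ on $B$.
On its domain, this system coincides with $g=h\circ f$.
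Let $L$ be a Lipschitz constant for the parametrizations of the cubes by $B'$.
Define $K$ as the set of $x\in M$ such that
$$
\dist\big(g^{\ell+tq^N}(x),\,g^\ell(x)\big)\le L\Delta_N
\qquad\text{for all }N\ge1\text{ and }\ell,t\ge0 .
$$
If $j_0$ was chosen large enough, then $m(K)>1-\eta$ by Lemma~\ref{l.main}.

The set $K$ is compact and $g(K)\subset K$.
Since $g^{q^N}\to\id$ on $K$, we have in fact $g(K)=K$.
On $K$, every iterate of $g$ is uniformly within $L\Delta_N$ of one of the first $q^N$ iterates.
So $g|K$ is equicontinuous.
For $x\in K$, the map $\ell\mapsto g^\ell(x)$ is uniformly continuous in the $q$-adic topology.
Hence it extends to a factor map from the $q$-adic adding machine onto the orbit closure of $x$.
This closure is covered by $q^N$ closed balls of radius $L\Delta_N$, so it has Hausdorff dimension zero.

Finally, $g|K$ has zero entropy, being equicontinuous.
Since $g$ is $C^s$ for some $s>1$, Pesin's entropy formula \cite{Ma} applies to the invariant measure $m|K$.
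So no Lyapunov exponent is positive at almost every point of $K$.
The exponents have sum zero, and therefore they all vanish.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.dichotomy}]
A conservative diffeomorphism without a global dominated splitting is a $C^1$-limit of smooth conservative diffeomorphisms that have an iterate equal to the identity on an open ball.
This follows from \cite{BDP,AM,Av,Te}; see the introduction of \cite{RH}.
So let $F$ be smooth, with $F^N=\id$ on a ball $U$.
Shrinking $U$ and reducing $N$, we may assume that the closures of $U,\dots,F^{N-1}(U)$ are disjoint, and that $m$ is Lebesgue measure in coordinates on $U$.

Conjugate the factors of $f_0$ by $\mathrm{diag}(\tau,1,\dots,1)$, with $\tau>0$ small.
The factor $S_{0,0}$ becomes the shear with profile $\tau\Psi_0$.
By Lemma~\ref{l.cutoff}, it has a cutoff $\Sigma$ that is $C^1$-close to the identity.
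The composition of the cutoffs of the other factors is the endpoint of a smooth, compactly supported, conservative isotopy.
So for large $N'$ it is a composition $G_{N'-1}\circ\dots\circ G_0$ of smooth conservative maps that are $C^1$-close to the identity.
These properties are preserved by conjugation with contracting similarities.

Let $\rho$ be a smooth conservative map supported in $U$, close to the identity, and equal to a rotation by $2\pi/N'$ near the center.
Take a small ball $U'$ near the center whose $N'$ rotated copies have disjoint closures.
By a homothety, move the supports of $\Sigma$ and of the maps $G_\nu$ into $U'$.
Put
$$
F_1=F\circ\rho\circ\prod_{0\le\nu<N'}\rho^\nu G_\nu\rho^{-\nu},
\qquad
f=F_1\circ\Sigma .
$$
The factors in the product have disjoint supports.
So $f$ is $C^1$-close to $F$, and it is $C^s$ for all $s<r$.
Let $P=NN'$. Then $F_1^P=G_{N'-1}\circ\dots\circ G_0$ on $U'$.

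If $h$ is close to the identity, an orbit of $h\circ f$ that starts in $U'$ does not return to the support of $\Sigma$ before time $P$.
So on $U'$ we have
$$
(h\circ f)^P=(h\circ F_1)^P\circ\Sigma=h'\circ F_1^P\circ\Sigma,
$$
where $h'$ is a composition of $P$ conjugates of $h$ by fixed smooth maps.
In particular, $h'$ is $C^r$-close to the identity.
After undoing the affine changes of coordinates, $(h\circ f)^P$ is thus given by an admissible system of level $0$.
The proof of Theorem~\ref{t.main} gives a compact set of positive volume with properties (2) and (3) for $(h\circ f)^P$.
The union of its first $P$ images under $h\circ f$ is the required set $K$.
\end{proof}

\begin{thebibliography}{ACW}

\bibitem[AK]{AK} D.~V. Anosov, A.~B. Katok. New examples in smooth ergodic theory. Ergodic diffeomorphisms. \emph{Trans. Moscow Math. Soc.} 23 (1970).

\bibitem[AM]{AM} A.~Arbieto, C.~Matheus. A pasting lemma and some applications for conservative systems. \emph{Ergodic Theory Dynam. Systems} 27 (2007).

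\bibitem[Av]{Av} A.~Avila. On the regularization of conservative maps. \emph{Acta Math.} 205 (2010).

\bibitem[AB]{AB} A.~Avila, J.~Bochi. Nonuniform hyperbolicity, global dominated splittings and generic properties of volume-preserving diffeomorphisms. \emph{Trans. Amer. Math. Soc.} 364 (2012).

\bibitem[ACW]{ACW} A.~Avila, S.~Crovisier, A.~Wilkinson. Diffeomorphisms with positive metric entropy. \emph{Publ. Math. IH\'ES} 124 (2016).

\bibitem[BMS]{BMS} H.~Bass, J.~Milnor, J.-P.~Serre. Solution of the congruence subgroup problem for $\mathrm{SL}_n$ ($n\ge3$) and $\mathrm{Sp}_{2n}$ ($n\ge2$). \emph{Publ. Math. IH\'ES} 33 (1967).

\bibitem[BV]{BV} J.~Bochi, M.~Viana. The Lyapunov exponents of generic volume-preserving and symplectic maps. \emph{Ann. of Math.} 161 (2005).

\bibitem[BDP]{BDP} C.~Bonatti, L.~J. D\'\i az, E.~R. Pujals. A $C^1$-generic dichotomy for diffeomorphisms: weak forms of hyperbolicity or infinitely many sinks or sources. \emph{Ann. of Math.} 158 (2003).

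\bibitem[CS]{CS} C.-Q. Cheng, Y.-S. Sun. Existence of invariant tori in three-dimensional measure-preserving mappings. \emph{Celestial Mech. Dynam. Astronom.} 47 (1990).

\bibitem[CW]{CW} C.-Q. Cheng, L.~Wang. Destruction of Lagrangian torus for positive definite Hamiltonian systems. \emph{Geom. Funct. Anal.} 23 (2013).

\bibitem[Ga]{Ga} P.~G\'acs. Reliable computation with cellular automata. \emph{J. Comput. System Sci.} 32 (1986).

\bibitem[KV]{KV} K.~Khodjasteh, L.~Viola. Dynamically error-corrected gates for universal quantum computation. \emph{Phys. Rev. Lett.} 102 (2009).

\bibitem[Ma]{Ma} R.~Ma\~n\'e. A proof of Pesin's formula. \emph{Ergodic Theory Dynam. Systems} 1 (1981).

\bibitem[OU]{OU} J.~C. Oxtoby, S.~M. Ulam. Measure-preserving homeomorphisms and metrical transitivity. \emph{Ann. of Math.} 42 (1941).

\bibitem[RH]{RH} J.~Rodriguez Hertz. A $C^1$-generic dichotomy: zero Lyapunov exponents or stable ergodicity. arXiv:2612.45457.

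\bibitem[St]{St} R.~Steinberg. Some consequences of the elementary relations in $\mathrm{SL}_n$. \emph{Contemp. Math.} 45 (1985).

\bibitem[TL]{TL} D.~Tang, Z.~Li. Generic ergodicity of volume-preserving $C^1$ diffeomorphisms. arXiv:2612.44215.

\bibitem[Te]{Te} P.~Teixeira. On the conservative pasting lemma. \emph{Ergodic Theory Dynam. Systems} 40 (2020).

\bibitem[Tu]{Tu} D.~Turaev. Maps close to identity and universal maps in the Newhouse domain. \emph{Comm. Math. Phys.} 335 (2015).

\bibitem[VKL]{VKL} L.~Viola, E.~Knill, S.~Lloyd. Dynamical decoupling of open quantum systems. \emph{Phys. Rev. Lett.} 82 (1999).

\bibitem[Xia]{Xia} Z.~Xia. Existence of invariant tori in volume-preserving diffeomorphisms. \emph{Ergodic Theory Dynam. Systems} 12 (1992).

\bibitem[Yo]{Yo} J.-C. Yoccoz. Travaux de Herman sur les tores invariants. \emph{Ast\'erisque} 206 (1992).

\end{thebibliography}

\end{document}
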